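\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\MA}{MA}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bb}{\mathsf b}
\newcommand{\ww}{\mathsf w}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\hh}{\mathfrak h}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}

\title{The doubly periodic Aztec diamond with a volume weight}
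\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study domino tilings of the Aztec diamond of size $n$ in which arbitrary
doubly periodic weights are combined with a factor $q^{\vol}$. The correlation
kernel is a double contour integral built from a matrix polynomial that solves
a $q$-difference equation of bounded degree. The case of two periodic weights
and $q=1$ is the one treated by Duits and Kuijlaars.

For $q=e^{-c/(2n)}$, with any real $c\neq0$, we determine the limit shape and
its phases. They are governed by two Harnack curves whose amoebas have holes of
equal areas. We also find the limit of the kernel at every point of the liquid
and gas regions, including their common boundary. No genericity assumption is
made on the weights.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns random domino tilings of the Aztec diamond with two kinds of
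weights at once. Periodic weights create gas regions, and a volume weight
$q^{\vol}$ puts the height function under pressure. The combined model is not
gauge equivalent to a periodic one, and a single spectral curve no longer
describes it.

The two periodic Aztec diamond was first solved by Chhita, Young and Johansson
\cite{CY,CJ}. Duits and Kuijlaars \cite{DK} used matrix valued orthogonal
polynomials to obtain a compact double contour integral for its correlation
kernel, and deduced the phase diagram and the limit of the kernel in the gas
phase. Their theorem has since been extended to larger periods
\cite{BD,Be,BoD}, to generic doubly periodic weights \cite{BB}, to Fock's
weights \cite{BdT,BoBo} and to other domains \cite{BBG}. There are also finer
results on fluctuations \cite{BN,CDF}. Exact expressions for the kernel exist
for very general weights \cite{BD,CD,BdT}, but the asymptotic results in these
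papers rest on a spectral curve that does not change with the size of the
domain. They do not cover $q\ne1$.

The volume weight goes back to \cite{EKLP}, and for one periodic weights the
kernel is in \cite{CY}. For periodic dimer models under a volume constraint,
Kenyon and Okounkov \cite{KO2} showed that the liquid part of a limit shape is
described by the spectral curve together with a second curve. The second curve
has to be found from the boundary conditions, which they did for lozenge tilings
of polygons. The geometry of such pairs of curves is studied in \cite{MO}. It is
also known that a volume weight turns the integrable dynamics of dimer weights
into equations of $q$-Painlev\'e type \cite{BGM,Se}. To our knowledge, neither
the limit shape nor the local limit was known for an Aztec diamond with both a
volume weight and a gas region.

We extend the kernel formula, the classification of phases and the gas limit of
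\cite{DK} to all doubly periodic weights with a volume weight. The second curve
turns out to be the Harnack curve whose amoeba has displaced tentacles and holes
of the same areas as the original one. The limit shape is a mountain pass value
of the difference of the two surface tensions. The kernel converges wherever the
slope is not frozen.

The double integral is derived in Section \ref{sec:kernel} by the
refactorization method of \cite{BD,CD}. What makes it usable is a $q$-difference
equation for the integrand. That inverse Kasteleyn matrices satisfy extra
difference equations of bounded degree was observed by Okounkov \cite{Ok} for
lozenge tilings. In Section \ref{sec:curve} we find the limiting spectral curve
of our equation by an averaging argument, in the spirit of \cite{Ok,OR}. Section
\ref{sec:shape} obtains the limit shape from the monotonicity of domino
shuffling. This follows the method of Zhang \cite{Zh}, and it extends a relation
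between limit shape and speed of growth that Chhita and Toninelli \cite{CT}
found for $q=1$. In Section \ref{sec:asymp} we analyze the kernel without
steepest descent. The difference equation leaves finitely many candidates for
the local limit, and the limit shape selects one of them.

We do not prove pointwise convergence of the kernel in the solid phase. Nor do
we obtain rates of convergence, or subleading terms such as the Pearcey term in
\cite{DK}.

\section{Statement of results}

\subsection{Definition of the model}

For $m,j\in\Z$ put a black vertex $\bb(m,j)$ at $(m,j+\frac12)$ and a white
vertex $\ww(m,j)$ at $(m+\frac12,j)$. Join $\ww(m,j)$ to
\[
 \bb(m,j),\qquad \bb(m,j-1),\qquad \bb(m+1,j),\qquad \bb(m+1,j-1)
\]
by edges with positive weights $\alpha_{m,j},\beta_{m,j},\gamma_{m,j},
\delta_{m,j}$, respectively. We assume that the weighting
$\omega=(\alpha,\beta,\gamma,\delta)$ has period $k$ in both indices. Every
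doubly periodic weighting is of this form for some $k$. The Aztec diamond of
size $n$ is the subgraph on the vertices in $[0,n]^2$, and domino tilings are
its perfect matchings.

Faces are identified with their centers. Those in $\Z^2$ are called even, and
those in $(\Z+\frac12)^2$ odd. The height function $h$ of a tiling is normalized
by $h(0,0)=n/4$. When an edge is crossed with its black end on the left, $h$
changes by $\frac14$ if the edge is vacant and by $-\frac34$ if it is occupied.
We give a tiling $\mathcal T$ the probability
\begin{equation}\label{eq:prob}
 \mathbb P(\mathcal T)\propto q^{\vol(\mathcal T)}\prod_{e\in\mathcal T}\omega(e),
 \qquad \vol(\mathcal T)=\sum_f h(f),\qquad q=e^{-\eps/2}.
\end{equation}

\subsection{Correlation kernel}

The factor $q^{\vol}$ has the same effect as multiplying $\beta_{m,j}$ by
$e^{\eps m}$ and $\delta_{m,j}$ by $e^{\eps(m+1/2)}$, as one checks by rotating
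two dimers around a face. Let $K$ be the Kasteleyn matrix of the diamond with
these modified weights and with a minus sign on the $\gamma$ edges. By
\cite{Ke}, the edges form a determinantal process:
\begin{equation}\label{eq:kenyon}
 \mathbb P(\ww_1\bb_1,\dots,\ww_r\bb_r\in\mathcal T)
 =\prod_{i=1}^r K(\ww_i,\bb_i)\,\det\big[K^{-1}(\bb_i,\ww_j)\big]_{i,j=1}^r .
\end{equation}

We define a map $\omega\mapsto\omega'$ on periodic weightings. With
$D_{m,j}=\alpha_{m,j}\delta_{m,j+1}+\gamma_{m,j}\beta_{m,j+1}$, it is
\begin{equation}\label{eq:shuffle}
 \alpha'_{m,j}=\frac{\alpha_{m,j}}{D_{m,j}},\quad
 \beta'_{m,j}=\frac{\beta_{m,j+1}}{D_{m,j}},\quad
 \gamma'_{m,j}=\frac{\gamma_{m+1,j}}{D_{m+1,j}},\quad
 \delta'_{m,j}=e^{\eps}\,\frac{\delta_{m+1,j+1}}{D_{m+1,j}} .
\end{equation}
Let $\omega^{(0)}$ be $\omega$ with $\delta$ multiplied by $e^{\eps/2}$, and let
$\omega^{(r+1)}=(\omega^{(r)})'$. To a periodic weighting we attach the
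$k\times k$ matrices
\begin{equation}\label{eq:LR}
\begin{gathered}
 L_m(z)=\alpha_m+e^{\eps m}z\,\beta_mS,\qquad
 R_m(z)=\gamma_m-e^{\eps m}z\,\delta_mS,\\
 A=R_{k-1}^{-1}L_{k-1}\cdots R_0^{-1}L_0 .
\end{gathered}
\end{equation}
Here matrix indices are taken modulo $k$, $Se_j=e_{j+1}$, and
$\alpha_m=\diag(\alpha_{m,j})_j$, with the same convention for the other
weights. A superscript $(r)$ refers to $\omega^{(r)}$, and we omit the
superscript $(0)$ on matrices. Put $\varrho=e^{k\eps}$ and, for $0\le m\le n$,
\begin{equation}\label{eq:M}
 M_m=L^{(1)}_{m-1}L^{(2)}_{m-2}\cdots L^{(m)}_0\;
 R^{(m+1)}_{-1}\cdots R^{(n)}_{-1},\qquad W_m=L_mM_m,\qquad B=A^{(n)} .
\end{equation}

Fix $0\le m'<n$. Let $\Sigma$ consist of small positively oriented circles
around the zeros of $\det W_{m'}$, and let $\Sigma_\infty$ be a large circle
around $\Sigma$ and $0$. A matrix function $F$ that is analytic on and inside
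$\Sigma$ is called \emph{separating} if $M_mW_{m'}^{-1}F$ is analytic there for
$0\le m\le m'$, and $M_mW_{m'}^{-1}(I-F)$ is analytic there for $m'<m\le n$.

\begin{theorem}\label{thm:formula}
Let $\omega$, $n$ and $q>0$ be arbitrary.
\begin{enumerate}
\item[\rm(a)] We have $M_{m+1}=R_m^{-1}L_mM_m$. If $M_m$ and $W_m$ are extended
to all $m\in\Z$ by this rule, then
\begin{equation}\label{eq:qdiff}
 M_{m+k}(z)=M_m(\varrho z)B(z),\qquad W_{m+k}(z)=W_m(\varrho z)B(z).
\end{equation}
\item[\rm(b)] For every separating $F$, the kernel
$K^{-1}(\bb(m,j),\ww(m',j'))$ is the $(j,j')$ entry of
\begin{multline}\label{eq:formula}
 -\frac{\chi_{m>m'}}{2\pi i}\oint_{\Sigma_\infty}
 M_m(z)W_{m'}(z)^{-1}z^{j'-j}\frac{dz}{z}\\
 +\frac1{(2\pi i)^2}\oint_{\Sigma_\infty}\frac{dz}{z}\oint_\Sigma\frac{dw}{z-w}\,
 M_m(z)W_{m'}(w)^{-1}F(w)\,\frac{w^{j'}}{z^{j}} .
\end{multline}
If no $\det L_i$ has a zero in common with a $\det R_{i'}$, where
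$0\le i,i'<n$, then one can take $F=I$ near the zeros of the $\det R_{i'}$ and
$F=0$ near the other zeros.
\end{enumerate}
\end{theorem}

\begin{remark}
For given $\omega$ and $n$, the last condition fails for at most finitely many
$q$. For the two periodic weights it fails only at $q=1$, where all zeros
collide at $z^2=1$. In that case $M_0$ corresponds to the matrix valued
orthogonal polynomial of \cite{DK}, and $F$ to the spectral projection in their
formula. The polynomial $M_m$ has degree $n$, whereas $B$ and $M_{m+k}M_m^{-1}$
have degrees that are bounded in terms of $k$.
\end{remark}

\subsection{Classification of phases}

From now on $n\to\infty$ and $n\eps\to c$, with a real constant $c\neq0$. The
characteristic polynomial of a periodic weighting is
\[
 P(z,\lambda)=\det(\lambda-A(z))\prod_{m=0}^{k-1}\det R_m(z),
\]
where we put $\eps=0$ in \eqref{eq:LR}. It is a polynomial in $z^k$ and
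$\lambda$. Let $\mathcal R(\xi,\eta)$ be the mean of $k^{-2}\log|P|$ over the
torus $|z|=e^\xi$, $|\lambda|=e^{k\eta}$, minus $(\xi+\eta)/2$. The surface
tension $\sigma=\sigma(\,\cdot\,;\omega)$ is the Legendre transform of
$\mathcal R$. It is a continuous convex function on the square of slopes
$\cN=[-\frac12,\frac12]^2$.

Let $\Lambda=\cN\cap\big(k^{-1}\Z^2-(\frac12,\frac12)\big)$. By \cite{KOS,MR},
the Monge--Amp\`ere measure of $\sigma$ on the interior $\cN^\circ$ is
\begin{equation}\label{eq:MA}
 \MA(\sigma)=\pi^2\,dp+\sum_{p\in\Lambda\cap\cN^\circ}|\cH_p|\,
 \boldsymbol\delta_p .
\end{equation}
Here $|\cdot|$ is area, and the subdifferential $\cH_p=\partial\sigma(p)$ is
either a point or the closure of a hole in the amoeba of $P$. We call $p$ a
\emph{gas slope} if $|\cH_p|>0$. All other points of $\cN^\circ$ are
\emph{liquid slopes}.

\begin{definition}
Let $\tilde\sigma$ be the continuous convex function on $\cN$ with
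\begin{equation}\label{eq:tilde}
 \MA(\tilde\sigma)=\MA(\sigma)\ \text{ in }\cN^\circ,\qquad
 \tilde\sigma(p)=\sigma(p)-c\,p_1p_2\ \text{ on }\partial\cN .
\end{equation}
For $x$ in the closure of $\cQ=(-\frac12,\frac12)^2$ put
\begin{equation}\label{eq:h}
 \psi_x(p)=p\cdot x+\frac{\tilde\sigma(p)-\sigma(p)}{c},\qquad
 \hh(x)=\sup_\Gamma\,\min_{p\in\Gamma}\psi_x(p),
\end{equation}
where $\Gamma$ runs over the paths in $\cN$ from $(-\frac12,\frac12)$ to
$(\frac12,-\frac12)$.
\end{definition}

By Proposition \ref{prop:curve} below, $\tilde\sigma$ exists, is unique, and is
itself the surface tension of a periodic weighting, up to an affine function.
This agrees with the theorem of Kenyon and Okounkov \cite{KO1} that the areas of
the holes and the positions of the tentacles are coordinates on the space of
Harnack curves. We write $\tilde\cH_p=\partial\tilde\sigma(p)$.

\begin{theorem}\label{thm:shape}
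For every periodic weighting and every $c\neq0$,
\[
 \max_f\Big|\tfrac1n h(f)-\hh\big(\tfrac1n f-(\tfrac12,\tfrac12)\big)\Big|
 \to0\qquad\text{in probability.}
\]
\end{theorem}

\begin{theorem}\label{thm:phases}
The function $\hh$ is continuously differentiable in $\cQ$.
\begin{enumerate}
\item[\rm(a)] {\rm Liquid phase.} The map
$X=(\nabla\sigma-\nabla\tilde\sigma)/c$ is a real analytic diffeomorphism from
the set of liquid slopes onto the set of $x\in\cQ$ for which $\nabla\hh(x)$ is
liquid. Its inverse is $\nabla\hh$.
\item[\rm(b)] {\rm Gas phase.} For each gas slope $p$, the set
$\{x\in\cQ:\nabla\hh(x)=p\}$ is compact and connected. Its area, in terms of a
Minkowski sum, is
\begin{equation}\label{eq:area}
 \frac{|\cH_p+\tilde\cH_p|-4|\cH_p|}{c^2}>0 .
\end{equation}
\item[\rm(c)] {\rm Solid phase.} At all other points,
$\nabla\hh\in\Lambda\cap\partial\cN$.
\end{enumerate}
\end{theorem}

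\subsection{Liquid and gas phases}

Let $\mathsf K(z,w)$ be the $k^2\times k^2$ Kasteleyn matrix of the graph modulo
$k\Z^2$ with edge entries $\alpha$, $\beta z$, $-\gamma w$, $\delta zw$. For
$s\in\cN^\circ$ and $(\xi,\eta)\in\partial\sigma(s)$ put
\begin{equation}\label{eq:Ks}
 K_s^{-1}(\bb(m,j),\ww(m',j'))=\frac1{(2\pi i)^2}
 \iint\limits_{|z|=e^\xi,\ |w|=e^\eta}
 \big[\mathsf K(z,w)^{-1}\big]_{(m,j),(m',j')}\,z^{j'-j}w^{m-m'}\frac{dz\,dw}{zw}.
\end{equation}
This is the kernel of the ergodic Gibbs measure $\mu_s$ of slope $s$ for the
weighting $\omega$, see \cite{KOS}.

\begin{theorem}\label{thm:local}
Let $x\in\cQ$ be any point with $s=\nabla\hh(x)\in\cN^\circ$. Let
$(m_n,j_n)\in k\Z^2$ with $(m_n,j_n)/n-(\frac12,\frac12)\to x$. Then, for all
fixed $m,j,m',j'$,
\begin{multline}\label{eq:local}
 \lim_{n\to\infty}e^{-\eps m_n(j-j')}
 K^{-1}\big(\bb(m_n+m,j_n+j),\ww(m_n+m',j_n+j')\big)\\
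 =K_s^{-1}(\bb(m,j),\ww(m',j')).
\end{multline}
In particular, the tiling seen from $(m_n,j_n)$ converges in law to $\mu_s$.
\end{theorem}

The exponential in \eqref{eq:local} is a gauge factor. Note that $x$ may lie on
the liquid-gas boundary and may be approached at any rate.

\subsection{Example: two periodic weights}

Let $k=2$, and give the four edges around the face $(m+\frac12,j+\frac12)$ the
weight $a>1$ if $m+j$ is even and $1/a$ otherwise. For $q=1$ this is the model
of \cite{DK}. The only gas slope is $0$, and
\[
 \cH_0=\{\cosh(\xi+\eta)+\cosh(\xi-\eta)\le a^2+a^{-2}\}.
\]
The values of $\sigma$ on $\partial\cN$ do not depend on $a$. Multiplying
$\alpha,\delta$ by $e^{c/4}$ and $\beta,\gamma$ by $e^{-c/4}$ changes them by
$-cp_1p_2$. Hence $\tilde\sigma$ is the surface tension of a biased two periodic
weighting as in \cite{BoD}, with a new value of $a$, and
\[
 \tilde\cH_0=\{e^{c/2}\cosh(\xi+\eta)+e^{-c/2}\cosh(\xi-\eta)\le E\}.
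\]
The constant $E$ is fixed by the single equation $|\tilde\cH_0|=|\cH_0|$.
Letting $p\to0$ in Theorem \ref{thm:phases}(a), we see that the liquid-gas
boundary consists of the points $(u-\tilde u)/c$, where $u\in\partial\cH_0$ and
$\tilde u\in\partial\tilde\cH_0$ have the same outer normal.

As a check, $E=a^2+a^{-2}+O(c^2)$ as $c\to0$. The point with normal $(1,1)$ then
tends to $2x_1=2x_2=(a^2-1)/(2\sqrt{a^4+1})$, which is the value given in
\cite{DK}.

\section{The correlation kernel}\label{sec:kernel}

\subsection{Refactorization: proof of Theorem \ref{thm:formula}(a)}

Let primes refer to $\omega'$. Then
\begin{equation}\label{eq:refactor}
 L_mR'_{m-1}=R_mL'_m .
\end{equation}
Indeed, the coefficients of $z^0$ and $z^2$ agree by inspection. For the
coefficient of $z$ we need, omitting the index $m$, that
\[
 \frac{\beta_j\gamma_{j-1}+\delta_j\alpha_{j-1}}{D_{j-1}}
 =\frac{\gamma_j\beta_{j+1}+\alpha_j\delta_{j+1}}{D_j},
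\]
and both sides are equal to $1$.

Let $M'_m$ be the products \eqref{eq:M} for size $n-1$, starting from
$\omega^{(1)}$ in place of $\omega^{(0)}$. By definition $M_0=R'_{-1}M'_0$ and
$M_{m+1}=L'_mM'_m$. By induction on $n$ we may use
$L'_{m-1}M'_{m-1}=R'_{m-1}M'_m$, so that $M_m=R'_{m-1}M'_m$ for $0\le m<n$. Now
\eqref{eq:refactor} gives $L_mM_m=R_mM_{m+1}$.

Next, insert $R_m^{-1}L_m=L'_m(R'_{m-1})^{-1}$ in the definition of $A$. Since
$R'_{k-1}(z)=R'_{-1}(\varrho z)$, we obtain
\begin{equation}\label{eq:lax}
 A'(z)=G(\varrho z)^{-1}A(z)G(z),\qquad G=R'_{-1}.
\end{equation}
After $n$ iterations this reads $A(z)M_0(z)=M_0(\varrho z)B(z)$, which is the
first identity in \eqref{eq:qdiff} for $m=0$. The others follow from
$L_{m+k}(z)=L_m(\varrho z)$ and $R_{m+k}(z)=R_m(\varrho z)$. \qed

\subsection{Inversion: proof of Theorem \ref{thm:formula}(b)}

Write $W=W_{m'}$ and $g(z)=z^{j'}e_{j'}$. Let $\varphi$ be the sum of the
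principal parts of $W^{-1}Fg$ inside $\Sigma$. For $z$ outside $\Sigma$,
\[
 \varphi(z)=\frac1{2\pi i}\oint_\Sigma W(w)^{-1}F(w)g(w)\frac{dw}{z-w}.
\]
Put $f_m=M_m(\varphi-\chi_{m>m'}W^{-1}g)$ for $0\le m\le n$. Inside $\Sigma$,
the function $\varphi-W^{-1}Fg$ is analytic. Since $F$ is separating, $f_m$ has
no poles. The polynomial $W$ has degree $n+1$ and an invertible leading
coefficient, and $j'\le n$. So $f_m$ is a vector polynomial of degree at most
$n-1$. By part (a),
\[
 L_mf_m-R_mf_{m+1}=\chi_{m=m'}\,g,\qquad 0\le m<n.
\]
Let $f(\bb(m,j))$ be the $j$th entry of the coefficient of $z^j$ in $f_m$. It
vanishes for $j=-1$ and $j=n$. The $j$th entry of the coefficient of $z^j$ in
the last identity shows that $Kf$ is the indicator function of $\ww(m',j')$.
This is \eqref{eq:formula}.

The last statement of the theorem holds because $M_mW^{-1}$ equals
$L_m^{-1}R_m\cdots R_{m'-1}L_{m'}^{-1}$ for $m\le m'$, and
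$R_{m-1}^{-1}L_{m-1}\cdots L_{m'+1}R_{m'}^{-1}$ for $m>m'$. \qed

\section{Evolution of the spectral curve}\label{sec:curve}

\subsection{Preliminaries}

We use the following known facts about an arbitrary periodic weighting.
\begin{enumerate}
\item[(F1)] In the variables $(z^k,\lambda)$, the equation $P=0$ defines an
irreducible Harnack curve, possibly with isolated real nodes. It has at most two
points on each torus, and $\partial_\lambda P\ne0$ at its non-real points. Each
hole of the amoeba is bounded by the image of a real oval. The function $\sigma$
is real analytic with positive definite Hessian at liquid slopes. On
$\partial\cN$ it is piecewise linear with breaks in $\Lambda$. See
\cite{KOS,KO1,Mi,MR}.
\item[(F2)] For $s\in\cN^\circ$, the measure $\mu_s$ is the only
$k\Z^2$-ergodic Gibbs measure of slope $s$ \cite{Sh,KOS}. It is mixing, by the
Riemann--Lebesgue lemma applied to \eqref{eq:Ks}.
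\item[(F3)] The function $\sigma(p;\omega)$ is jointly continuous. If $\delta$
is multiplied by $e^t$, it is concave and differentiable in $t$. The derivative
is $-\rho(p;\omega)$, where $\rho=\rho_\delta$ is the fraction of dimers of type
$\delta$ at slope $p$ \cite{KOS,Sh}.
\end{enumerate}
By (F3) and concavity, $\rho$ is jointly continuous. By (F3) and \eqref{eq:MA},
the areas $|\cH_p|$ are continuous in $\omega$. The definition of the height
gives
\[
 p_1+\tfrac12=\rho_\beta+\rho_\delta,\qquad p_2+\tfrac12=\rho_\gamma+\rho_\delta .
\]
Thus $\rho_\alpha=\rho-p_1-p_2$, and $\rho=(p_1+\frac12)(p_2+\frac12)$ on
$\partial\cN$. We put
\begin{equation}\label{eq:v}
 v(p;\omega)=\tfrac14+\tfrac12(p_1+p_2)-\rho(p;\omega),
\end{equation}
so that $v=-p_1p_2$ on $\partial\cN$.

We also use two standard facts on the Monge--Amp\`ere equation \cite{Fi}. By the
comparison principle, the difference of two continuous convex functions with the
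same measure attains its extrema over any bounded open set on the boundary of
that set. By Aleksandrov's estimate, a convex function is bounded in terms of
its boundary values and its total Monge--Amp\`ere mass.

A periodic gauge transformation multiplies the weights at each vertex by a
positive periodic factor. It adds a constant to $\sigma$ and conjugates $A$ by a
constant diagonal matrix. The map \eqref{eq:shuffle} is the urban renewal of
\cite{Pr}, and it induces a homeomorphism of the space of gauge classes. For
$\eps=0$ it multiplies $P$ by a constant, by \eqref{eq:lax}. Hence, by (F3),
\begin{equation}\label{eq:step}
 \sigma(p;\omega')=\sigma(p;\omega)+\text{const}-\eps\rho(p;\omega')+o(\eps),
\end{equation}
uniformly for $p\in\cN$ and $\omega$ in a compact set. On $\partial\cN$ there is
no error term.

The next lemma is the properness argument of \cite{KO1}, adapted to the square
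lattice.

\begin{lemma}\label{lem:compact}
Suppose that in a family of weightings the areas $|\cH_p|$ are bounded, and
$\sigma|_{\partial\cN}$ is bounded modulo constants. Then the family is
relatively compact modulo gauge.
\end{lemma}

\begin{proof}
Scale the weights so that $\sigma|_{\partial\cN}$ is bounded. Then $\sigma$ is
bounded by Aleksandrov's estimate, and so is $\mathcal R(0,0)$. By Mahler's
inequality the coefficients of $P$ are bounded. Matchings of the torus graph
that contribute to the same coefficient have the same sign \cite{KOS}, so every
matching has bounded weight. The values of $\sigma$ at the four corners show
that the product of all edge weights is bounded below.

Take every edge once, and alternately add and remove the edges of a cycle. The
result is a $4$-regular bipartite multigraph, hence a union of four matchings.
So the alternating product of the weights along each oriented cycle is bounded.
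These products determine the gauge class.
\end{proof}

\subsection{The areas of the holes}

\begin{lemma}\label{lem:adiabatic}
Let $\mathcal K$ be a compact set of weightings for all of which $p$ is a gas
slope. If $\omega^{(r)}\in\mathcal K$ modulo gauge for $r_1\le r\le r_2$, then
the areas $|\cH_p|$ for $\omega^{(r_1)}$ and $\omega^{(r_2)}$ differ by
$O(|\eps|+(r_2-r_1)\eps^2)$.
\end{lemma}

\begin{proof}
The matrix $A$ in \eqref{eq:LR} is also the matrix, at $\eps=0$, of a periodic
weighting within $O(\eps)$ of the given one. So its spectral curve is Harnack
and has an oval for $p$. Push this oval slightly off the real locus and lift it
to a loop $\mathcal C$ in the variables $(z,\lambda)$. We choose $\mathcal C$ to
avoid the zeros of the $\det R_m$, $0\le m<k$, which include those of $\det G$.
Along $\mathcal C$ the eigenvalue $\lambda$ is simple. Take smooth right and
left eigenvectors $\phi,\phi^*$ with $\phi^*\phi=1$, and define
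\[
 I(A)=\re\oint_{\mathcal C}\log\lambda\,\frac{dz}z,\qquad
 J(A)=\re\oint_{\mathcal C}\phi^*d\phi .
\]
On the oval, $z$ and $\lambda$ have constant arguments. So $I(A)$ is $k$ times
the area of the hole, for the appropriate orientation.

Rescaling $\phi$ changes the second integral by an element of $2\pi i\Z$, and so
does not change $J$. The matrix $P\cdot(\lambda-A)^{-1}$ is polynomial, by
Cramer's rule for the block cyclic system formed by the $L_m$ and $R_m$. Hence,
by (F1), the projection $\phi\phi^*$ is holomorphic off the real locus, and $J$
is invariant under deformations of $\mathcal C$ there. The two sides of the oval
are complex conjugate, and the different lifts are related by a constant
conjugation of $A$, so they all give the same $J$. Thus $J$ is well defined and
gauge invariant. Both $I$ and $J$ are locally smooth functions of the weights,
since the $z$-projection of $\mathcal C$ can be kept fixed under small
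perturbations.

Let $G_z=dG/dz$. By \eqref{eq:lax}, $A'$ is conjugate to
$(1-k\eps zG_zG^{-1}+O(\eps^2))A$. First order perturbation of a simple
eigenvalue gives
\[
 I(A')-I(A)=-k\eps\re\oint_{\mathcal C}\phi^*G_zG^{-1}\phi\,dz+O(\eps^2).
\]
On the other hand $A'=G^{-1}AG+O(\eps)$, and $G^{-1}AG$ has the eigenvectors
$G^{-1}\phi$ and $\phi^*G$. Hence
\[
 J(A')-J(A)=-\re\oint_{\mathcal C}\phi^*G_zG^{-1}\phi\,dz+O(\eps).
\]
Therefore $I-k\eps J$ changes by $O(\eps^2)$ in one step. By compactness the
error is uniform and $J$ is bounded. Summing over $r$ proves the lemma.
\end{proof}

\begin{proposition}\label{prop:curve}
Modulo gauge, the weightings $\omega^{(r)}$, $0\le r\le n$, lie in a compact set
that does not depend on $n$. For $0\le t\le1$, problem \eqref{eq:tilde} with
$ct$ in place of $c$ has a unique solution $\sigma_t$. If $r/n\to t$, then every
limit point of $\omega^{(r)}$ has surface tension $\sigma_t$ up to an affine
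function, and
\begin{equation}\label{eq:sumv}
 \frac1n\sum_{i=1}^r v(p;\omega^{(i)})\to\frac{\sigma_t(p)-\sigma(p)}c
 \qquad\text{uniformly on }\cN .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:step}, on $\partial\cN$ we have
\begin{equation}\label{eq:bdry}
 \sigma(p;\omega^{(r)})=\sigma(p;\omega^{(0)})+\text{const}
 -r\eps(p_1+\tfrac12)(p_2+\tfrac12).
\end{equation}
Stop the iteration at $r=n$, or earlier if some area exceeds its initial value
by $1$. Up to that time the weightings lie in a fixed compact set, by Lemma
\ref{lem:compact}. One step changes each area by $o(1)$, by uniform continuity.
Fix $\kappa>0$. During any stretch of time in which an area is at least
$\kappa$, it changes by $O(1/n)$, by Lemma \ref{lem:adiabatic}. So each area
stays within $\kappa+o(1)$ of its initial value. Hence there is no early stop
for large $n$, and all areas are constant up to $o(1)$.

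By \eqref{eq:MA} and \eqref{eq:bdry}, the surface tension of a limit point,
corrected by an affine function, solves the boundary value problem. Uniqueness
is the comparison principle. Finally, summing \eqref{eq:step} gives
\eqref{eq:sumv} up to an affine function. That function tends to zero, since
both sides of \eqref{eq:sumv} are $-tp_1p_2+o(1)$ on $\partial\cN$.
\end{proof}

In particular $\tilde\sigma=\sigma_1$. Let $\tilde P$ be the characteristic
polynomial of a limit point of $\omega^{(n)}$. Since $\tilde\sigma-\sigma$ is
not affine and both curves are irreducible,
\begin{equation}\label{eq:coprime}
 \text{no rescaling of $z$ and $\lambda$ in $P$ gives it a common factor with
 $\tilde P$.}
\end{equation}

\section{The limit shape}\label{sec:shape}

\subsection{Saddle points}

On $\partial\cN$ we have
\begin{equation}\label{eq:psibdry}
 \psi_x(p)=x_1x_2-(p_1-x_2)(p_2-x_1).
\end{equation}
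We call $\pm(\frac12,-\frac12)$ the high corners and $\pm(\frac12,\frac12)$ the
low corners. For $x\in\cQ$, the function $\psi_x$ increases strictly along each
side from the low corner to the high corner. For $x\in\partial\cQ$ it equals
$x_1x_2$ along a whole side, and it follows that $\hh(x)=x_1x_2$.

We call $p\in\cN$ a \emph{pass} if there are paths $\Gamma_+$ joining the high
corners and $\Gamma_-$ joining the low corners, both through $p$, such that
$\pm(\psi_x-\psi_x(p))>0$ on $\Gamma_\pm\setminus\{p\}$. Any path between the
high corners meets any path between the low corners. Hence there is at most one
pass, and $\psi_x(p)=\hh(x)$ there. The counting of sectors in the next proof is
a classical argument of Rad\'o.

\begin{lemma}\label{lem:pass}
For $x\in\cQ$ there is a pass $p(x)$. It is a liquid slope or a point of
$\Lambda$. A liquid slope is a critical point of $\psi_x$, where
$x\in\mathbb R^2$, if and only if $x\in\cQ$ and it equals $p(x)$. In that case
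$\det D^2\psi_x<0$ there.
\end{lemma}

\begin{proof}
By the comparison principle, every component of $\{\psi_x>t\}$ or
$\{\psi_x<t\}$ meets $\partial\cN$. For $x\in\cQ$ it therefore contains a high
or a low corner, respectively. On the connected set of liquid slopes, $\psi_x$
is analytic and not constant. Since $\det D^2\sigma=\det D^2\tilde\sigma$ there,
it solves the elliptic equation
\[
 \tr\big(\operatorname{adj}(D^2\sigma+D^2\tilde\sigma)\,D^2\psi_x\big)=0 .
\]

Suppose that a liquid slope $p$ is critical, and let $t=\psi_x(p)$. After a
linear change of variables, the leading Taylor term of $\psi_x-t$ is harmonic of
degree $d\ge2$. So there are $2d$ sectors of alternating signs at $p$. Two
sectors of the same sign lie in different components, since otherwise a Jordan
curve would cut off a component of the other sign from $\partial\cN$. Hence
$\psi_x-t$ changes sign at least $2d$ times on $\partial\cN$. By
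\eqref{eq:psibdry} this forces $x\in\cQ$ and $d=2$. The four sectors are then
joined to the four corners. So $p$ is a pass, and $\det D^2\psi_x(p)<0$.

Now let $x\in\cQ$, suppose that there is no liquid critical point, and put
$t=\hh(x)$. The level set $\{\psi_x=t\}$ has finitely many points in
$\Lambda\cup\partial\cN$, which we call vertices. Away from them it is a smooth
curve across which $\psi_x-t$ changes sign. By the comparison principle it
contains no Jordan curve. So each smooth piece is an arc whose ends converge to
two vertices, and no two arcs have the same ends. Thus the level set is a finite
plane graph.

By the definition of $\hh$, the high corners lie in one component of
$\{\psi_x\ge t\}$, but not in one component of $\{\psi_x>t\}$. Apart from
finitely many points, the first set is the closure of the second. So either
$\{\psi_x>t\}$ has two components whose closures meet, or it has one component
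whose closure contains the remaining high corner. Boundary points of the faces
of a finite plane graph are accessible. We therefore get a path $\Gamma_+$
between the high corners on which $\psi_x>t$ except at one point. By planar
duality, $t$ is also the infimum of $\max_\Gamma\psi_x$ over paths between the
low corners, and the same argument gives $\Gamma_-$. The two paths meet, so
their exceptional points coincide. This point is a pass.

It remains to locate the pass. Near a liquid slope that is not critical,
$\psi_x$ is strictly monotone in some direction. The same holds near a point of
$\partial\cN\setminus\Lambda$. Indeed, $\sigma$ and $\tilde\sigma$ are affine
along the side near such a point. By convexity their derivatives parallel to the
side are continuous up to the side, where \eqref{eq:psibdry} applies. In both
cases $\{\psi_x>t\}$ is connected near the point. If the point were a pass,
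$\Gamma_+$ could be moved off it, which contradicts $t=\hh(x)$.
\end{proof}

\begin{lemma}\label{lem:perturb}
Let $x\in\cQ$, and let $\varphi$ range over a bounded equicontinuous family of
functions on $\cN$. If $\psi_x$ is replaced by $\psi_x+\tau\varphi$ in
\eqref{eq:h}, then the value becomes $\hh(x)+\tau\varphi(p(x))+o(\tau)$ as
$\tau\to0$, uniformly in $\varphi$.
\end{lemma}

\begin{proof}
The value lies between the minimum of $\psi_x+\tau\varphi$ on $\Gamma_+$ and its
maximum on $\Gamma_-$. The points where these are attained tend to $p(x)$.
\end{proof}

\subsection{Phases: proof of Theorem \ref{thm:phases}}

By Lemma \ref{lem:perturb}, $\hh$ is differentiable and $\nabla\hh(x)=p(x)$.
Parts (a) and (c) follow from Lemma \ref{lem:pass}, since $\nabla\psi_x=x-X$.

A limit of $p(x')$ as $x'\to x$ is either in $\Lambda$ or the liquid critical
point of $\psi_x$. It cannot lie in $\partial\cN\setminus\Lambda$, because near
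such a point the derivative of $\psi_{x'}$ parallel to the side stays away from
zero. So the set of limits is finite. By Mal\'y's theorem \cite{Ma}, the
gradient of a differentiable function maps closed discs to connected sets. Hence
the set of limits is also connected, and $\nabla\hh$ is continuous.

For (b), let $\mathcal D$ be a small closed disc around a gas slope $p$. Then
$X(\partial\mathcal D)=(\nabla\hh)^{-1}(\partial\mathcal D)$ is a Jordan curve
in $\cQ$. For a convex function $u$ that is smooth near $\partial\mathcal D$ we
have $\frac12\oint_{\partial\mathcal D}\nabla u\times d\nabla u
=\MA(u)(\mathcal D)$. By the parallelogram law, the signed area enclosed by the
curve is
\[
 c^{-2}\big(2\MA(\sigma)+2\MA(\tilde\sigma)-\MA(\sigma+\tilde\sigma)\big)(\mathcal D).
\]
As $\mathcal D$ shrinks, this tends to
$c^{-2}(4|\cH_p|-|\cH_p+\tilde\cH_p|)$. The two holes have equal areas, and by
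\eqref{eq:coprime} they are not translates of each other. So the limit is
negative, by the Brunn--Minkowski inequality and its equality case. The curve
therefore runs clockwise when $\mathcal D$ is small. As $X$ reverses
orientation, it maps the inner side of $\partial\mathcal D$ to the inside of the
curve. By continuity, $(\nabla\hh)^{-1}(\mathcal D)$ is the closed Jordan
domain. Intersecting over $\mathcal D$ proves (b). \qed

\subsection{Domino shuffling: proof of Theorem \ref{thm:shape}}

We need a standard concentration bound, valid for any edge weights. If two faces
$f,f'$ of an Aztec diamond are joined by a dual path of length $\ell$, then
\begin{equation}\label{eq:conc}
 \mathbb P\big(|h(f)-h(f')-\E[h(f)-h(f')]|\ge u\big)\le2e^{-u^2/(2\ell)} .
\end{equation}
To see this, superimpose two independent tilings. Given the resulting loops, the
difference of the two height increments is a sum of independent signs, one for
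each of the at most $\ell$ loops that separate $f$ from $f'$. Jensen's
inequality transfers the bound on the exponential moment to one tiling.

Let $h_N$, $0\le N\le n$, be the height function of the diamond of size $N$ with
the weighting $\omega^{(n-N)}$ and the factors $e^{\eps m}$ of \eqref{eq:LR}. We
use coordinates centered at the middle of the diamond and write $H_N=\E h_N$.
Domino shuffling \cite{EKLP,Pr} couples these functions as follows, see
\cite[Section 2]{CT}. The odd faces for $h_N$ are even faces for $h_{N+1}$ and
keep their heights. The heights at the odd faces for $h_{N+1}$ are then sampled
independently from their conditional laws.

Each new height has one or two admissible values. The smallest and the largest
are nondecreasing functions of the four neighbors. If they differ, the
probability of the larger one depends only on the weights. So two height
functions driven by the same randomness stay ordered.

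For $\eps=0$, the same step in the whole plane takes $\mu_p$ for $\omega'$ to
$\mu_p$ for $\omega$, see \cite[Section 2.2]{CT}. Under $\mu_p$, the mean of
$h(f)-p\cdot f$ over odd faces exceeds its mean over even faces by
$\frac14-\rho_\alpha-\frac12(p_1+p_2)$, which is \eqref{eq:v}. So the step
raises the mean over even faces by $v(p;\omega')$.

Fix $p\in\cN^\circ$ and $\kappa>0$. We claim that there is an $\ell_0$ with the
following property. For large $n$ and each $N\le n-\ell_0$ there is an
$\ell\in[1,\ell_0]$ such that
\begin{equation}\label{eq:compare}
 H_{N+\ell}(y)-p\cdot y\le\max_{|y'-y|_\infty\le\ell}\big(H_N(y')-p\cdot y'\big)
 +\sum_{i=0}^{\ell-1}v(p;\omega^{(n-N-i)})+\kappa\ell
\end{equation}
for all $y$ for which the box lies in the diamond of size $N$.

Let $\omega_*$ be a weighting in the compact set of Proposition
\ref{prop:curve}. Take an independent sample of $\mu_p$ for $\omega_*$, with
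height function $g$ normalized by $g(y)=h_N(y)$. Let $Z$ be the maximum of
$h_N-g$ over the box, which is an integer. By \eqref{eq:conc} for $h_N$ and the
ergodic theorem for $g$, as $\ell\to\infty$,
\[
 \E Z\le\max_{|y'-y|_\infty\le\ell}\big(H_N(y')-H_N(y)-p\cdot(y'-y)\big)+o(\ell).
\]
Fix $\ell=\ell(\omega_*)$ large, and evolve $g+Z$ for $\ell$ steps of the
dynamics with $\eps=0$. Its mean at $y$ increases by the sum of the
corresponding values of $v$, up to $O(1)$. If $n$ is large and $\omega^{(n-N)}$
is close to $\omega_*$ modulo gauge, then the transition probabilities and the
values of $v$ in these steps are as close as we like to those for $h_N$. Heights
change by $O(1)$ in each step, so monotonicity gives \eqref{eq:compare}. A
finite cover of the compact set proves the claim.

The functions $H_{\lfloor tn\rfloor}(nx)/n$ are equicontinuous in the limit on
the cone $|x|_\infty\le t/2\le1/2$. Let $u(t,x)$ be a subsequential limit. It
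equals $x_1x_2/t$ on the lateral boundary. Put
$\Psi_t=(\sigma_1-\sigma_{1-t})/c$. We iterate \eqref{eq:compare}, use
\eqref{eq:sumv}, and let $\kappa\to0$. For $|x|_\infty<t/2$ and small $\tau>0$
this gives
\begin{equation}\label{eq:dpp}
 u(t,x)-p\cdot x\le\max_{|x'-x|_\infty\le\tau}\big(u(t-\tau,x')-p\cdot x'\big)
 +\Psi_t(p)-\Psi_{t-\tau}(p).
\end{equation}
By continuity, \eqref{eq:dpp} holds for all $p\in\cN$.

Let $\hh_t(x)$ be the value \eqref{eq:h} for the function $p\cdot x+\Psi_t(p)$.
It is continuous on the cone and agrees with $u$ on the lateral boundary. Lemmas
\ref{lem:pass} and \ref{lem:perturb} apply to it, with
$(\sigma_{1-t},\sigma_1,ct,x/t)$ in place of $(\sigma,\tilde\sigma,c,x)$.
Suppose that $u-\hh_t-\kappa t$ has a positive maximum at $(t,x)$ for some
$\kappa>0$. Then $|x|_\infty<t/2$. Let $p$ be the pass at this point. The
functions $(\Psi_t-\Psi_{t-\tau})/\tau$ are bounded and equicontinuous by
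\eqref{eq:sumv}. So Lemma \ref{lem:perturb} gives, for $|x'-x|_\infty\le\tau$,
\[
 u(t-\tau,x')\le u(t,x)+p\cdot(x'-x)-\Psi_t(p)+\Psi_{t-\tau}(p)
 -\kappa\tau+o(\tau).
\]
This contradicts \eqref{eq:dpp}. Hence $u\le\hh_t$. The same proof with all
inequalities reversed gives $u\ge\hh_t$. Thus $H_n(nx)/n\to\hh(x)$ uniformly,
and \eqref{eq:conc} completes the proof. \qed

\section{Asymptotic analysis of the kernel}\label{sec:asymp}

\subsection{Preliminaries}\label{sec:prelim}

Fix $x\in\cQ$, and consider points $y_n=(m_n,j_n)\in k\Z^2$ with
$y_n/n-(\frac12,\frac12)\to x$. Reflection in the diagonal exchanges the colors
and preserves heights, so the reflected model is again of the form
\eqref{eq:prob}. We make the following reductions for both models.

For fixed $n$, the matrix $K^{-1}$ is continuous in $\eps$. By avoiding
countably many values of $\eps$, we may assume that the set $\mathcal Z$ of
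zeros of all $\det R_i$, $i\in\Z$, contains no zero of any $\det L_i$. Then $F$
can be taken to be $I$ near $\mathcal Z$ and $0$ elsewhere. We write
$\oint_{\mathcal Z}$ for $2\pi i$ times the sum of the residues of a rational
function at the points of $\mathcal Z$. Note that
$\varrho\mathcal Z=\mathcal Z$.

Multiplying all $M_m$ on the right by a constant matrix does not change
\eqref{eq:formula}, and it conjugates $B$. By Proposition \ref{prop:curve} we
may therefore pass to a subsequence along which $\omega^{(n)}$, and hence $B$,
converges.

We replace $z$ by $e^{-\eps m_n}z$ in all matrices. This produces the gauge
factor in \eqref{eq:local}, which we absorb in $K^{-1}$. For fixed $m$, the
matrices $L_{m_n+m}$ and $R_{m_n+m}$ then converge to those of $\omega$ at
$\eps=0$.

Finally, if $\zeta^k=1$, then $z\mapsto\zeta z$ preserves $\mathcal Z$ and
conjugates all our matrices by $\diag(\zeta^i)$. Consequently
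\begin{equation}\label{eq:sym}
 \text{the $(i,i')$ entry of \eqref{eq:formula} vanishes unless }
 i-i'\equiv j-j'\pmod k .
\end{equation}

\subsection{Recurrence relations}

Let $M=M_{m_n+m}$ and $W=W_{m_n+m}$ with $m$ fixed. We view $Y=M$ or $Y=W^{-1}$
as a vector of length $k^2$. By \eqref{eq:qdiff},
\begin{equation}\label{eq:system}
 Y(\varrho z)=T(z)Y(z).
\end{equation}
The matrix $T$ has a denominator $d(z)$, which we take to be the product of the
determinants of the factors of $B$ and of $L_i,R_i$ for
$m_n+m\le i\le m_n+m+k$. The polynomials $d$ and $dT$ have bounded degrees and
converge as $n\to\infty$, with limits that depend only on $x$ and on $m$ modulo
$k$. The eigenvalues of the limit $T_\infty(z)$ are, up to inversion, the ratios
of an eigenvalue of the periodic matrix $A(z)$ and an eigenvalue of $\lim B(z)$.
So \eqref{eq:coprime} gives
\begin{equation}\label{eq:nonzero}
 \det(u-T_\infty(\,\cdot\,))\not\equiv0\qquad\text{for every }u>0 .
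\end{equation}

The coefficients of $Y$ may be exponentially large, and they may cancel in the
combinations that we need. The next lemma is not affected by such cancellations.

\begin{lemma}\label{lem:rec}
For each $D$ there is a nonzero polynomial $\pi$, independent of $m$ and of the
choice of $y_n$, with the following property. Let $V_n$ be arbitrary matrices
such that $dV_n$ is a Laurent polynomial with exponents in $[-D,D]$. Let
\[
 a_n(j)=\oint_{\Sigma_\infty}\tr(V_nM)(z)\,z^{-j}\frac{dz}z
 \qquad\text{or}\qquad
 a_n(j)=\oint_{\mathcal Z}\tr(V_nW^{-1})(z)\,z^{j}\frac{dz}z ,
\]
where $\Sigma_\infty$ surrounds all poles. If $a(j)=\lim_n a_n(j_n+j)$ exists
for every $j\in\Z$, then $\pi$, applied to the shift in $j$, annihilates $a$.
\end{lemma}

\begin{proof}
Regard $\varrho$ and the coefficients of $d$ and $dT$ as independent variables.
Let $\cO_0$ be the ring of rational functions of these variables that are
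regular at their limit point, and let $\mm$ be its maximal ideal. Adjoin to
$\cO_0$ the coefficients of $dV$ as indeterminates, together with $z^{\pm1}$ and
all $1/d(\varrho^iz)$, $i\in\Z$. The resulting ring $\cO$ is a localization of a
polynomial ring over $\cO_0$, so it is Noetherian.

Identify $V$ with the row vector $Y\mapsto\tr(VY)$. On row vectors
$U\in\cO^{k^2}$ define $(\Theta U)(z)=U(\varrho z)T(z)$. By \eqref{eq:system},
$(UY)(\varrho z)=(\Theta U)(z)Y(z)$. The operator $\Theta$ is $\cO_0$-linear,
and modulo $\mm$ it is multiplication by $T_\infty$. Write
$\chi(z,u)=\det(u-T(z))=\sum_i\chi_i(z)u^i$. By the Cayley--Hamilton theorem,
$\chi(\Theta)=\sum_i\chi_i\Theta^i$ maps $\cO^{k^2}$ into $\mm\cO^{k^2}$. Its
$N$th power therefore maps into $\mm^N\cO^{k^2}$.

The submodule $\mathcal M=\sum_{i\ge0}\cO\,\Theta^iV$ is stable under $\Theta$.
By the Artin--Rees lemma \cite[Chapter 10]{AM}, there is an $N$ such that
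$\mm^N\cO^{k^2}\cap\mathcal M\subset\mm\mathcal M$. Hence
$\chi(\Theta)^NV\in\mm\mathcal M$. After clearing denominators we obtain a
finite relation
\[
 \sum_ib_i(z)\,\Theta^iV=0,\qquad
 \sum_ib_i(z)u^i\equiv d(z)^{N'}\chi(z,u)^N\pmod{\mm},
\]
with Laurent polynomials $b_i(z)=\sum_lb_{il}z^l$. The $b_{il}$ are polynomials
over $\cO_0$ in the coefficients of $dV$.

Specialize to the $n$th data, with $V_n$ rescaled so that the coefficients of
$dV_n$ have norm one. Then $\sum_ib_iu^i$ converges to
$d_\infty^{N'}\chi_\infty^N$. The identity
$\sum_ib_i(z)(V_nY)(\varrho^iz)=0$ remains true, with the same $b_i$, when the
rescaling is undone. For $Y=M$ it gives
\[
 \sum_{i,l}b_{il}\,\varrho^{i(j-l)}a_n(j-l)=0 .
\]
The numbers $\varrho^{j_n+j}$ tend to a limit $u>0$ that depends only on $x$. So
$a$ satisfies the recurrence with symbol $d_\infty(z)^{N'}\chi_\infty(z,u)^N$,
which is nonzero by \eqref{eq:nonzero}. The case $Y=W^{-1}$ is the same, because
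$\varrho\mathcal Z=\mathcal Z$. We take for $\pi$ the product of the
characteristic polynomials of these recurrences, over both cases and all $m$
modulo $k$.
\end{proof}

\subsection{The possible local limits}

\begin{proposition}\label{prop:rigid}
Fix $x$ and a subsequence as in Section \ref{sec:prelim}. There is a finite set
$\mathcal S$ such that the following holds for every choice of $y_n$. Suppose
that, along a further subsequence, the tiling seen from $y_n$ converges in law
to $\nu$, and that
\begin{equation}\label{eq:cone}
 \E_\nu[h(a)-h(0)]\le s\cdot a+\kappa|a|,\qquad a\in k\Z^2,
\end{equation}
where the closed disc with center $s$ and radius $\kappa$ lies in $\cN^\circ$.
Then $\nu=\mu_{s'}$ for some $s'\in\mathcal S$ with $|s'-s|\le\kappa$, and
$K^{-1}$ seen from $y_n$ converges to $K_{s'}^{-1}$.
\end{proposition}

\begin{proof}
\emph{Step 1: the kernel converges.} The bound \eqref{eq:conc} passes to $\nu$.
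With \eqref{eq:cone} and the Borel--Cantelli lemma it gives, $\nu$-almost
surely,
\begin{equation}\label{eq:flex}
 \limsup_{f\to\infty}\frac{h(f)-h(0)}{|f_1|+|f_2|}<\frac12 .
\end{equation}
Orient all edges from white to black, and orient the occupied edges from black
to white as well. We claim that this directed graph is strongly connected. If
not, there is a nonempty proper set of vertices with no outgoing edge. Its
boundary edges are vacant and have their black ends in the set. Following the
boundary with the set on the left, we get a dual path along which $h$ increases
by $\frac14$ at each step. Such a path is infinite and does not return to a
face. Two consecutive steps move it by one unit along a coordinate axis. This
contradicts \eqref{eq:flex}.

Hence any two vertices $\bb,\ww$ lie on a closed directed walk. The vertex set
$U$ of this walk is matched to itself. Moreover, $U\setminus\{\bb',\ww'\}$ has a
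perfect matching for all black $\bb'$ and white $\ww'$ in $U$: switch the edges
along a simple directed path from $\bb'$ to $\ww'$. By countability, we can fix
such a set $U$ and a matching of $U$ that has positive $\nu$-probability.

Let $K^{-1}_U$ be the submatrix of $K^{-1}$ on $U$. By \eqref{eq:kenyon}, its
determinant and all its cofactors are probabilities of local events, divided by
signed products of edge weights. So they converge, and the determinant has a
nonzero limit. Therefore
\[
 K_U^{-1}=\det(K_U^{-1})\,\big(\operatorname{adj}K_U^{-1}\big)^{-1}
\]
converges to a limit that is determined by $\nu$. We call the limiting kernel
$K_\infty^{-1}$. If $\nu=\mu_{s'}$, then the same formula holds for
$K_{s'}^{-1}$, and so $K_\infty^{-1}=K_{s'}^{-1}$.

\medskip
\emph{Step 2: $\nu$ is quasi-periodic.} For two fixed columns consider
\[
 \Delta(j,j')=K^{-1}(\bb(m,j+k),\ww(m',j'+k))-K^{-1}(\bb(m,j),\ww(m',j')).
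\]
In this difference the single integral in \eqref{eq:formula} cancels. In the
double integral, $1/(z-w)$ is replaced by the Laurent polynomial
$((w/z)^k-1)/(z-w)$. Fix one of $j,j'$, restrict the other to a residue class
modulo $k$, and extend by zero. By \eqref{eq:sym}, the resulting sequence has
the form in Lemma \ref{lem:rec}. By Step 1 it converges near $y_n$.

So on each pair of residue classes the limit of $\Delta$ is annihilated by $\pi$
in both variables, and it is an exponential polynomial. It follows that
$t\mapsto K_\infty^{-1}(\bb+(0,kt),\ww+(0,kt))$ is an exponential polynomial,
with bases in a finite set that does not depend on $\bb$ and $\ww$.

Let $\mathcal E$ be a local event. By \eqref{eq:kenyon},
$t\mapsto\nu(\mathcal E+(0,kt))$ is an exponential polynomial. It is bounded on
$\Z$, so it is a trigonometric polynomial. Its frequencies lie in a finite set
that is the same for all translates of $\mathcal E$. The reflected model gives
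the same conclusion for horizontal translations. Hence
$a\mapsto\nu(\mathcal E+a)$ is a trigonometric polynomial on $k\Z^2$.

\medskip
\emph{Step 3: $\nu$ is ergodic.} The average $\bar\nu$ of the translates of
$\nu$ exists by Step 2. It is an invariant Gibbs measure for $\omega$. The
discrete gradient of $a\mapsto\E_\nu[h(a)-h(0)]$ is a trigonometric polynomial,
so this function is $s'\cdot a+O(1)$ for some $s'$. By \eqref{eq:cone},
$|s'-s|\le\kappa$, and thus $s'\in\cN^\circ$. By \eqref{eq:conc},
$h(a)-h(0)=s'\cdot a+o(|a|)$ in $\bar\nu$-probability. So almost all ergodic
components of $\bar\nu$ have slope $s'$, and $\bar\nu=\mu_{s'}$ by (F2).

For a character $\theta$ of $k\Z^2$, let $\nu_\theta(\mathcal E)$ be the mean of
$\overline{\theta(a)}\,\nu(\mathcal E+a)$. This is additive in $\mathcal E$, and
$|\nu_\theta(\mathcal E)|\le\bar\nu(\mathcal E)$. So $\nu_\theta$ has a bounded
density with respect to $\mu_{s'}$, and the density is an eigenfunction of the
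translations. Since $\mu_{s'}$ is mixing, $\nu_\theta=0$ for $\theta\ne1$.
Therefore $\nu=\mu_{s'}$.

\medskip
\emph{Step 4: there are finitely many possible slopes.} In the column $m=m_n$
put
\[
 \Pi(j,j')=\sum_iK^{-1}(\bb(m,j),\ww(m,i))\,K(\ww(m,i),\bb(m,j')).
\]
For $j,j'\in k\Z$ let $\Xi(j,j')=\sum_{l=0}^{k-1}\Pi(j+l,j'+l)$. The sum over
$i$ inserts a factor $L_m(w)$ in \eqref{eq:formula}. With
$\Omega(t)=\diag(1,t,\dots,t^{k-1})$ we get
\[
 \Xi(j,j')=\frac1{(2\pi i)^2}\oint_{\Sigma_\infty}\frac{dz}z
 \oint_{\mathcal Z}\frac{dw}{z-w}\,\Phi(z,w)\frac{w^{j'}}{z^j},\qquad
 \Phi(z,w)=\tr\big(\Omega(w/z)M(z)M(w)^{-1}\big).
\]
We use this formula to define $\Xi$ for all $j$. By the symmetry behind
\eqref{eq:sym}, it vanishes for $j\notin k\Z$.

Substitute $(\varrho z,\varrho w)$ for $(z,w)$. This shows that
$(\varrho^{j-j'}-1)\Xi(j,j')$ is the same integral with $\Phi$ replaced by
$\Phi(\varrho z,\varrho w)-\Phi(z,w)$. Let $A_m=M_{m+k}M_m^{-1}$. By
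\eqref{eq:qdiff} this difference is $\tr(V(z,w)M(z))$, where
\[
 V(z,w)=B(z)^{-1}B(w)M(w)^{-1}A_m(w)^{-1}\Omega(w/z)A_m(z)-M(w)^{-1}\Omega(w/z).
\]
We have $V(w,w)=0$. Thus $d(z)V(z,w)/(z-w)$ is a Laurent polynomial in $z$ of
bounded degree, and this remains true after integration over $w$. So Lemma
\ref{lem:rec} applies to the sequence
$\frac{\varrho^{j-j_n}-1}{\varrho-1}\,\Xi(j,j_n)$. We conclude that $\pi$
annihilates $j\mapsto j\,\Xi_\infty(j)$, where
$\Xi_\infty(j)=\lim_n\Xi(j_n+j,j_n)$.

We now compute $\Xi_\infty$ from \eqref{eq:Ks}, with
$(\xi,\eta)\in\partial\sigma(s')$. The block of $\mathsf K^{-1}$ for column $0$,
multiplied on the right by $L_0$, is $(A-w^k)^{-1}A$. Taking the trace and
integrating over $w$ gives
\[
 \Xi_\infty(j)=\frac1{2\pi i}\oint_{|z|=e^\xi}\mathfrak n(z)\,z^{-j}\frac{dz}z ,
\]
where $\mathfrak n(z)$ is the number of eigenvalues of $A(z)$ of modulus greater
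than $e^{k\eta}$. The mean of $\mathfrak n$ is
$\Xi_\infty(0)=k(\frac12-s_2')$.

Suppose that this mean is not an integer. By (F1), $\mathfrak n$ is a step
function, and it is not constant. Integration by parts shows that
$j\,\Xi_\infty(j)$ is a linear combination, with nonzero coefficients, of the
sequences $z_*^{-j}$, where $z_*$ runs over the jumps. So $1/z_*$ is a zero of
$\pi$. At a jump we have $|z_*|=e^\xi$, and $P(z_*,\cdot)$ has a zero of modulus
$e^{k\eta}$. This leaves finitely many possibilities for $(\xi,\eta)$, and hence
for $s'=\nabla\mathcal R(\xi,\eta)$.

The reflected model gives the same conclusion if $k(\frac12-s_1')$ is not an
integer. In the remaining case $s'\in\Lambda$, which is a finite set.
\end{proof}

\subsection{Liquid and gas phases: proof of Theorem \ref{thm:local}}

It suffices to show that every subsequence has a further subsequence along which
\eqref{eq:local} holds. So we may make the reductions of Section
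\ref{sec:prelim}. Choose $\kappa>0$ such that the closed disc of radius $\kappa$
around $s=\nabla\hh(x)$ lies in $\cN^\circ$ and contains no point of
$\mathcal S\setminus\{s\}$.

Let $H=\E h$. By Theorem \ref{thm:shape} and the differentiability of $\hh$ at
$x$, there are radii $r_n\to\infty$ with $r_n=o(n)$ such that
\[
 H(y)-H(y_n)-s\cdot(y-y_n)=o(r_n)\qquad\text{uniformly for }|y-y_n|\le r_n .
\]
Let $y_n'$ maximize $H(y)-s\cdot y-\kappa|y-y_n|$ over the points of $k\Z^2$ in
this disc. Then $|y_n'-y_n|=o(r_n)$. So for each $a\in k\Z^2$ and all large $n$,
\begin{equation}\label{eq:touch}
 H(y_n'+a)-H(y_n')-s\cdot a\le\kappa\big(|y_n'+a-y_n|-|y_n'-y_n|\big)\le\kappa|a| .
\end{equation}
Pass to a subsequence along which the tiling seen from $y_n'$ converges in law.
The limit satisfies \eqref{eq:cone}. By Proposition \ref{prop:rigid} and the
choice of $\kappa$, the limit is $\mu_s$, and the kernel seen from $y_n'$
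converges to $K_s^{-1}$. In particular, the left-hand side of \eqref{eq:touch}
tends to zero.

If $y_n'\ne y_n$, then one of the four vectors $a=(\pm k,0),(0,\pm k)$ makes the
middle term of \eqref{eq:touch} at most $-\kappa k/3$. This is impossible for
large $n$. Hence $y_n'=y_n$ eventually, and \eqref{eq:local} follows. \qed

\begin{thebibliography}{99}
\small
\bibitem{AM} M.F. Atiyah and I.G. Macdonald, \emph{Introduction to Commutative
Algebra}, Addison-Wesley, 1969.
\bibitem{Be} T. Berggren, Domino tilings of the Aztec diamond with doubly
periodic weightings, Ann. Probab. 49 (2021), 1965--2011.
\bibitem{BB} T. Berggren and A. Borodin, Geometry of the doubly periodic Aztec
dimer model, arXiv:2306.07482.
\bibitem{BBG} T. Berggren, A. Borodin and T. George, Dimer models on astroidal
zig-zag graphs, arXiv:2605.03896.
\bibitem{BD} T. Berggren and M. Duits, Correlation functions for determinantal
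processes defined by infinite block Toeplitz minors, Adv. Math. 356 (2019).
\bibitem{BN} T. Berggren and M. Nicoletti, Gaussian free field and discrete
Gaussians in periodic dimer models, arXiv:2502.07241.
\bibitem{BGM} M. Bershtein, P. Gavrylenko and A. Marshakov, Cluster integrable
systems, $q$-Painlev\'e equations and their quantization, arXiv:1711.02063.
\bibitem{BoBo} A.I. Bobenko and N. Bobenko, Dimers and M-curves: limit shapes
from Riemann surfaces, arXiv:2407.19462.
\bibitem{BoD} A. Borodin and M. Duits, Biased $2\times2$ periodic Aztec diamond
and an elliptic curve, Probab. Theory Related Fields 187 (2023).
\bibitem{BdT} C. Boutillier and B. de Tili\`ere, Fock's dimer model on the Aztec
diamond, arXiv:2405.20284.
\bibitem{CDF} S. Chhita, D. Dauvergne and T. Finn, The Airy line ensemble at the
rough-smooth boundary, arXiv:2602.24063.
\bibitem{CD} S. Chhita and M. Duits, On the domino shuffle and matrix
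refactorizations, Comm. Math. Phys. 401 (2023).
\bibitem{CJ} S. Chhita and K. Johansson, Domino statistics of the two-periodic
Aztec diamond, Adv. Math. 294 (2016), 37--149.
\bibitem{CT} S. Chhita and F.L. Toninelli, The domino shuffling algorithm and
Anisotropic KPZ stochastic growth, Ann. H. Lebesgue 4 (2021); arXiv:1906.07231.
\bibitem{CY} S. Chhita and B. Young, Coupling functions for domino tilings of
Aztec diamonds, Adv. Math. 259 (2014), 173--251.
\bibitem{DK} M. Duits and A.B.J. Kuijlaars, The two periodic Aztec diamond and
matrix valued orthogonal polynomials, J. Eur. Math. Soc. 23 (2021);
arXiv:1712.05636.
\bibitem{EKLP} N. Elkies, G. Kuperberg, M. Larsen and J. Propp, Alternating-sign
matrices and domino tilings I, II, J. Algebraic Combin. 1 (1992).
\bibitem{Fi} A. Figalli, \emph{The Monge--Amp\`ere Equation and Its
Applications}, European Mathematical Society, 2017.
\bibitem{Ke} R. Kenyon, Local statistics of lattice dimers, Ann. Inst. H.
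Poincar\'e Probab. Statist. 33 (1997), 591--618.
\bibitem{KO1} R. Kenyon and A. Okounkov, Planar dimers and Harnack curves, Duke
Math. J. 131 (2006), 499--524.
\bibitem{KO2} R. Kenyon and A. Okounkov, Limit shapes and the complex Burgers
equation, Acta Math. 199 (2007), 263--302.
\bibitem{KOS} R. Kenyon, A. Okounkov and S. Sheffield, Dimers and amoebae, Ann.
of Math. 163 (2006), 1019--1056.
\bibitem{Ma} J. Mal\'y, The Darboux property for gradients, Real Anal. Exchange
22 (1996/97), 167--173.
\bibitem{Mi} G. Mikhalkin, Real algebraic curves, the moment map and amoebas,
Ann. of Math. 151 (2000), 309--326.
\bibitem{MO} G. Mikhalkin and A. Okounkov, Geometry of planar log-fronts, Mosc.
Math. J. 7 (2007), 507--531.
\bibitem{MR} G. Mikhalkin and H. Rullg{\aa}rd, Amoebas of maximal area, Int.
Math. Res. Not. 2001, 441--451.
\bibitem{Ok} A. Okounkov, Noncommutative geometry of random surfaces,
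arXiv:0907.2322.
\bibitem{OR} A. Okounkov and E. Rains, Noncommutative geometry and Painlev\'e
equations, Algebra Number Theory 9 (2015).
\bibitem{Pr} J. Propp, Generalized domino-shuffling, Theoret. Comput. Sci. 303
(2003), 267--301.
\bibitem{Se} M. Semenyakin, Topological string amplitudes and Seiberg--Witten
prepotentials from the counting of dimers in transverse flux, arXiv:2206.02162.
\bibitem{Sh} S. Sheffield, Random surfaces, Ast\'erisque 304 (2005).
\bibitem{Zh} X. Zhang, Domino shuffling height process and its hydrodynamic
limit, preprint, 2018.
\end{thebibliography}

\end{document}
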